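\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\sg}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\bf On Singular Sets of the Classical and Fractional Yamabe Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the compact sets $K\subset\Sn$, $n\ge3$, whose complement carries a complete conformal metric given by a weak solution of the Yamabe equation of order $2\sg\in(0,n)$ with constant positive curvature. For $\sg\ge1/2$, they are exactly the sets, other than single points, on which a certain Bessel capacity vanishes. For $\sg<1/2$ this criterion fails, and we give one that is valid for all orders. We first prove a gluing theorem for infinitely many Delaunay-type ends. Then we distribute the ends over $K$ by means of Wolff potentials. The case $\sg=1$ settles the singular Yamabe problem on the sphere in positive curvature: a domain $\Sn\setminus K$ has a complete conformal metric of constant positive scalar curvature if and only if $K$ is not a single point and $C_{1+2/n,\,n/2}(K)=0$.
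\end{abstract}

\section{Introduction and Main results}

This paper is about the singular sets of positive solutions of
\begin{equation}\label{eq}
(-\Delta)^\sg u=u^p\quad\text{in }\R^n\setminus K,\qquad p=\frac{n+2\sg}{n-2\sg},
\end{equation}
where $n\ge3$, $0<\sg<n/2$ and $K$ is compact. Throughout we put
$$
m=\frac{n-2\sg}{2},\qquad\text{so that}\quad m(p+1)=n,\quad m(p-1)=2\sg .
$$
Equation \eqref{eq} says that the metric $u^{2/m}|dx|^2$ has constant positive $Q$-curvature of order $2\sg$, which for $\sg=1$ is a multiple of the scalar curvature. The singular Yamabe problem on the sphere, which goes back to Loewner--Nirenberg \cite{LN} and Schoen--Yau \cite{SY}, asks for which $K$ there is a \emph{complete} conformal metric on $\Sn\setminus K$ for which this curvature is constant.

For $\sg=1$, the negative case was settled by Labutin \cite{La} with a Wiener test. Karakhanyan \cite{Ka} settled the scalar flat case, where the condition is the vanishing of the Bessel capacity $C_{1+2/n,\,n/2}(K)$. In the positive case, the restriction $\dim K\le\frac{n-2}{2}$ goes back to \cite{SY}, and solutions have been constructed for special sets. See Schoen \cite{Sc} and Mazzeo--Pacard \cite{MP2} for finite sets, and Mazzeo--Pacard \cite{MP1} and Pacard \cite{Pa} for disjoint unions of smooth submanifolds. There are also examples in which $K$ is a limit set produced by the construction itself \cite{Sc,SY}. To our knowledge, no characterization was known in the positive case.

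For other orders, dimension restrictions were found by Gonz\'alez--Mazzeo--Sire \cite{GMS}; see also Ma--Qing \cite{MQ}. Solutions were constructed for finite sets in \cite{DPGW,ADGW,AWY}, for smooth submanifolds of dimension less than $m$ in \cite{ACDFGW} ($\sg<1$) and \cite{HS} ($\sg=2$), and for smooth submanifolds of dimension $m$ in \cite{CD} ($\sg=1/2$). Isolated singularities of \eqref{eq} were analyzed in \cite{CGS,CJSX}, and more recently in \cite{ADORW,JLX,Ko}. A solution that is invariant along $\R^k$ solves a subcritical equation in $\R^{n-k}\setminus\{0\}$. The exponents treated by Yang and Zou \cite{YZ} correspond exactly to $0<k<m$, and for $\sg<1$ their theorem says that such a solution, if singular, is comparable to $\dist(x,\R^k)^{-m}$ near $\R^k$. In particular its metric is complete there.

Here we consider arbitrary compact sets $K\subsetneq\Sn$, for which no local model is available. Let $g_0$ be the round metric and let $P_\sg$ be the conformally covariant operator on $\Sn$ that corresponds to $(-\Delta)^\sg$. We say that $u\in L^1(\Sn)$ is \emph{complete along $K$} if $u$ is positive and continuous on $\Sn\setminus K$, and every curve in $\Sn\setminus K$ that leaves all compact subsets has infinite length in the metric $u^{2/m}g_0$. A \emph{complete solution} is a nonnegative $u\in L^p(\Sn)\cap C^\infty(\Sn\setminus K)$ that is complete along $K$ and satisfies $P_\sg u=u^p$. Equations and inequalities for $P_\sg u$ are always meant in the sense of distributions on all of $\Sn$. Our main theorem reads as follows.

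\begin{theorem}\label{T1}
Let $n\ge3$ and $\frac12\le\sg<\frac n2$, and let $K\subsetneq\Sn$ be a compact set with at least two points. The following are equivalent.
\begin{itemize}
\item[(1)] There is a complete solution on $\Sn\setminus K$.
\item[(2)] There is a function $u$, complete along $K$, with $P_\sg u\ge0$.
\item[(3)] The Bessel capacity $C_{\alpha,\,m+1}(K)$ is zero, where $\alpha=\frac{n-m}{m+1}$.
\end{itemize}
\end{theorem}

For the scalar curvature, no assumption across $K$ is needed.

\begin{corollary}\label{C1}
A domain $\Omega\subset\Sn$, $n\ge3$, carries a complete conformal metric of constant positive scalar curvature if and only if $\Sn\setminus\Omega$ is not a single point and
$$
C_{1+\frac2n,\,\frac n2}(\Sn\setminus\Omega)=0 .
$$
\end{corollary}

To state the criterion for all orders, we regard $K$ as a subset of $\R^n$ by stereographic projection from a point outside $K$. For a measure $\nu\ge0$ on $\R^n$, let $|\nu|$ be its mass and $\nu_E$ its restriction to $E$. Its Riesz and Wolff potentials are
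$$
I\nu(x)=\gamma\int\frac{d\nu(y)}{|x-y|^{2m}},\qquad
\W\nu(x)=\int_0^\infty\nu(B_r(x))^{1/m}\,\frac{dr}{r^2},
$$
where $\gamma^{-1}=\int(1+|y|^2)^{-mp}dy$. We call $\nu$ \emph{$\Lambda$-admissible} if $\int(I\nu_E)^p\,dx\le\Lambda\nu(E)$ for all Borel sets $E$. We call $K$ \emph{$\sg$-null} if, for some fixed $\Lambda$, there are $\Lambda$-admissible measures $\nu$ of arbitrarily small mass with $\W\nu\ge1$ on $K$.

\begin{theorem}\label{T2}
Let $n\ge3$ and $0<\sg<\frac n2$, and let $K\subsetneq\Sn$ be a compact set with at least two points. The following are equivalent.
\begin{itemize}
\item[(1)] There is a complete solution on $\Sn\setminus K$.
\item[(2)] There is a nonnegative $u\in L^p(\Sn)$, complete along $K$, with $P_\sg u\ge u^p$.
\item[(3)] $K$ is $\sg$-null.
\end{itemize}
These conditions hold whenever the Hausdorff dimension of $K$ is less than $m$. If $\sg<\frac12$, they imply $\mathcal H^m(K)=0$.
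\end{theorem}

\begin{remark}
A single point must be excluded, by the Liouville theorems in \cite{CGS,CLO,Li}. Condition (3) of Theorem \ref{T1} holds if $\mathcal H^m(K)<\infty$, and it implies $\dim K\le m$; see \cite[Section 5.1]{AH}. So for $\sg\ge\frac12$ every compact set of finite $\mathcal H^m$ measure, other than a point, is the singular set of a complete solution, however irregular it is. Sets with $0<\mathcal H^m(K)<\infty$ also show that Theorem \ref{T1} is false for every $\sg<\frac12$.
\end{remark}

The link between completeness and Wolff potentials appears for $\sg=1$ in \cite{Ka}, and our proof of necessity is in the same spirit. The main new point is existence. We attach an infinite chain of bubbles to each point of a countable subset of $K$. Such chains come from Schoen \cite{Sc}, and our ansatz for a single end is that of Ao--DelaTorre--Gonz\'alez--Wei \cite{ADGW}. Seen from a distance, a chain is a small point mass, and we choose these masses so that together they push every point of $K$ to infinite distance. There are two difficulties. First, the ends accumulate on each other and their necks have no common size. We handle this by a reduction in which the error at each bubble is small relative to the interactions of that same bubble. Second, these errors could add up along an infinite chain. We exclude this by a Pohozaev identity whose kernel has a sign.

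Section 2 recalls three known results. In Section 3 we prove the gluing theorem. In Section 4 we choose the ends and prove the results stated above.

\section{Preliminaries}

We write $B_r(x)$ for the closed ball. Measures are nonnegative Radon measures, and we identify a function with the measure of which it is the density. Constants $c,C>0$ depend only on $n$ and $\sg$ unless indicated, and $a\approx b$ means $cb\le a\le Cb$. We write $\W_\rho\nu$ for the integral defining $\W\nu$, taken over $r\ge\rho$ only. For finite $\nu$ and $\rho>0$ it is a continuous function.

The \emph{bubbles}
$$
U_{x_0,\la}(x)=\Big(\frac{\la}{\la^2+|x-x_0|^2}\Big)^m,\qquad U=U_{0,1},
$$
satisfy $I(U_{x_0,\la}^p)=U_{x_0,\la}$ and $\int U_{x_0,\la}^p=\la^m/\gamma$. Let
$$
z(y)=(z^0(y),z'(y))=\Big(\frac{1-|y|^2}{1+|y|^2},\frac{2y}{1+|y|^2}\Big)\in\Sn,\qquad z(\infty)=-e_0 .
$$
The kernel of $P_\sg^{-1}$ is a multiple of $|z-\tilde z|^{-2m}$; see \cite{Be}. Hence, if $P_\sg\tilde u\ge0$ and $\tilde u$ is bounded near $-e_0$, then $u=c\,U\cdot(\tilde u\circ z)$ equals $I\mu$ a.e., for a measure $\mu$ with $\int U\,d\mu<\infty$. With the right constant $c$, the relations $P_\sg\tilde u=\tilde u^p$ and $P_\sg\tilde u\ge\tilde u^p$ become $\mu=u^p$ and $\mu\ge u^p$. So we work with the equation $u=I(u^p)$ in $\R^n$.

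The first result we need is Wolff's inequality, together with the dual description of capacity; see \cite{HW} and \cite[Sections 2.5 and 4.5]{AH}.

\begin{proposition}\label{Wolff}
For every measure $\nu$,
\begin{equation}\label{wolff}
\int(I\nu)^pdx\approx\int\!\!\int_0^\infty\Big(\frac{\nu(B_r(y))}{r^m}\Big)^{p-1}\frac{dr}r\,d\nu(y)
\approx\int\!\!\int_0^\infty\Big(\frac{\nu(B_r(x))}{r^{2m}}\Big)^{p}\frac{dr}r\,dx .
\end{equation}
A compact set $K$ has $C_{\alpha,m+1}(K)=0$ if and only if $\int\W\nu\,d\nu=\infty$ for every probability measure $\nu$ on $K$.
\end{proposition}

The second is due to Maz'ya and Verbitsky \cite[Theorem 2.1]{MV}. We state their trace inequality in dual form.

\begin{proposition}\label{MV}
If $I\mu<\infty$ a.e. and $I((I\mu)^p)\le I\mu$ a.e., then there is $\Lambda$ such that $\int(I(g\mu))^pdx\le\Lambda\int g^pd\mu$ for all $g\ge0$. In particular, $\mu$ is $\Lambda$-admissible.
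\end{proposition}

The third is the nondegeneracy of the bubble. Put $d\pi=U^{p+1}dy$ and $Ag=U^{-1}I(U^pg)$. Fix $s\in(1,2]$ with $s<\frac n{2m}$, and let $s'$ be its conjugate exponent. Note that $s<p$. Fix also $\zeta\in C_c^\infty(\R^n;\R^{n+1})$, supported in $B_1(0)$, with $\int\zeta\otimes z\,d\pi=\mathrm{Id}$. Norms in the next statement refer to $\pi$.

\begin{proposition}\label{lin}
The operator $A$ is symmetric, $A1=1$, and $A$ is bounded from $L^1$ to $L^s$ and from $L^{s'}$ to $L^\infty$. The kernel of $1-pA$ in $L^s$ is spanned by the components of $z$. For $g\in L^1$ and $c=\int gz\,d\pi$, there is a unique $\psi=Sg\in L^s$ with
$$
(1-pA)\psi=A(g-c\cdot\zeta),\qquad\int\psi z\,d\pi=0 .
$$
Moreover $\|Sg\|_s\le C\|g\|_1$ and $\|Sg\|_\infty\le C\|g\|_{s'}$.
\end{proposition}

Indeed, $z$ carries $\pi$ to a multiple of the surface measure and $A$ to the operator with kernel $c|z-\tilde z|^{-2m}$. Its eigenvalue on spherical harmonics of degree $k$ is $\prod_{l=0}^{k-1}\frac{l+m}{l+n-m}$ (see \cite{Be}), which equals $1/p$ only for $k=1$. The rest is the Fredholm alternative.

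\section{Gluing of Infinitely Many Ends}

Consider a countable family of bubbles $U_b=U_{x_b,\la_b}$ with bounded centers and $\sum_b\la_b^m<\infty$. Its sum $V=\sum_bU_b$ is finite a.e. A subscript $b$ on $z,\zeta,\pi,A,S$ denotes the same object transported by $x=x_b+\la_by$. Thus $d\pi_b=U_b^{p+1}dx$ and $A_bg=U_b^{-1}I(U_b^pg)$. Define
$$
\theta_{bb'}=\int U_{b'}^pU_b=\theta_{b'b},\qquad
\theta_b=\sum_{b'\ne b}\theta_{bb'},\qquad
F_{bb'}=\int U_{b'}^pU_b\,z_b\in\R^{n+1}.
$$
One may think of $F_{bb'}$ as the force with which $b'$ attracts $b$.

\begin{lemma}\label{inter}
We have
\begin{equation}\label{theta}
\theta_{bb'}\approx\frac{(\la_b\la_{b'})^m}{(\la_b+\la_{b'}+|x_b-x_{b'}|)^{2m}} .
\end{equation}
Let $\ell=\la_{b'}/\la_b$ and $y'=(x_{b'}-x_b)/\la_b$. Then $F_{bb'}/\theta_{bb'}\to-e_0$ as $\ell+|y'|\to\infty$, and $F_{bb'}/\theta_{bb'}-z(y')\to0$ as $\ell\to0$, uniformly for $|y'|\le1$.
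\end{lemma}

\begin{proof}
By scaling let $U_b=U$. For \eqref{theta} we may assume $\ell\le1$ by symmetry. On the ball of radius $(1+|y'|)/2$ about $y'$ we have $U\approx U(y')$, so this ball contributes $\approx\ell^mU(y')$. Outside it $U_{b'}\le C\ell^mU_{y',1}$, and $\int U_{y',1}^pU\le CI(U_{y',1}^p)(0)=CU(y')$. This proves \eqref{theta}.

As $\ell+|y'|\to\infty$, the integral of $U_{b'}^pU$ over any fixed ball is $O(\theta_{bb'}^p)=o(\theta_{bb'})$. As $\ell\to0$, the same is true outside any ball of fixed radius about $y'$. The two limits follow.
\end{proof}

We call the family \emph{$\ve$-sparse} if $\theta_b\le\ve$ for all $b$, and
\begin{equation}\label{sparse}
I(w^p)\le(1+\ve)w\quad\text{a.e., whenever $w$ is the sum of a subfamily.}
\end{equation}
This is all that the Lyapunov--Schmidt reduction requires.

\begin{proposition}\label{red}
For every $\eta\in(0,1)$ there is $\ve>0$ with the following property. For each $\ve$-sparse family there are $h\in L^\infty(\R^n)$ and $c_b\in\R^{n+1}$ such that $u=(1+h)V$ satisfies
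\begin{equation}\label{reduced}
u=I\Big(u^p-\sum_bU_b^p\,c_b\cdot\zeta_b\Big),\qquad
\|h\|_\infty\le\eta,\qquad
\Big|c_b-\sum_{b'\ne b}F_{bb'}\Big|\le\eta\,\theta_b .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: existence.} Let $G=V^p-\sum_bU_b^p\ge0$. By \eqref{sparse}, $IG\le\ve V$. For a collection $\Psi=(\psi_*,(\psi_b)_b)$ of bounded functions put
$$
\|\Psi\|=\max\Big\{\ve^{-1/2}\|\psi_*\|_\infty,\ \sup_b\|\psi_b\|_\infty\Big\},\qquad
h=\psi_*+\sum_b\frac{U_b}V\psi_b .
$$
On the ball $\|\Psi\|\le2\sqrt\ve$, where $|h|\le4\sqrt\ve$, consider the system
\begin{equation}\label{system}
\psi_*=V^{-1}I\big(G(1+h)^p\big),\qquad \psi_b=S_bg_b,\quad\text{where } g_b=(1+h)^p-1-p\psi_b .
\end{equation}
At $\Psi=0$ the right-hand side has norm at most $\sqrt\ve$. Its first component has Lipschitz constant at most $C\sqrt\ve$. For the other components write
$$
g_b=\big[(1+h)^p-1-ph\big]+p\psi_*+p\sum_{b'\ne b}\frac{U_{b'}}V(\psi_{b'}-\psi_b),
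$$
and note that
\begin{equation}\label{frac}
\int\Big(1-\frac{U_b}V\Big)^{s'}d\pi_b\le\int(V-U_b)U_b^p=\theta_b .
\end{equation}
By Proposition \ref{lin}, they have Lipschitz constant at most $C(\sqrt\ve+\ve^{1/s'})$. So for small $\ve$ the contraction principle solves \eqref{system}. Put $c_b=\int g_bz_b\,d\pi_b$, so that $|c_b|\le C\sqrt\ve$. Then
$$
U_b(1+\psi_b)=I\big(U_b^p[(1+h)^p-c_b\cdot\zeta_b]\big).
$$
Summing over $b$ and adding $V\psi_*$ gives the equation in \eqref{reduced}.

\emph{Step 2: the estimate for $c_b$.} Fix $b$, write $\theta=\theta_b$, and take norms with respect to $\pi_b$. Put
$$
H=\frac{V-U_b}{U_b},\qquad f=\sum_{b'\ne b}\frac{U_{b'}^p}{U_b^p},\qquad \phi=\frac u{U_b}-1=H+h(1+H).
$$
Then $H=A_bf$, $\|f\|_1=\|H\|_1=\theta$ and $\|H\|_s\le C\theta$. In particular $\phi\in L^s$. Also $f\le H^p$, and $\|H^p\|_1=\int U_b^p\,I((V-U_b)^p)\le(1+\ve)\theta$ by \eqref{sparse}. Hence
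\begin{equation}\label{Hf}
\|H^p-f\|_1\le\ve\theta .
\end{equation}
With $N=(1+\phi)^p-1-p\phi$, the equation for $u$ reads
$$
(1-pA_b)\phi=A_b(N+e-c_b\cdot\zeta_b),\qquad\text{where } |e|\le C\sqrt\ve f .
$$
Testing with $z_b$ gives
\begin{equation}\label{cb}
c_b=\int(N+e)z_b\,d\pi_b .
\end{equation}
Therefore $\phi-S_b(N+e)$ lies in the kernel of $1-pA_b$, and
$$
\|\phi\|_s\le C\|N+e\|_1+C\Big|\int\phi z_b\,d\pi_b\Big| .
$$
By \eqref{system}, $|\phi-\psi_b|\le2H+CU_b^{-1}IG$. Moreover $\|U_b^{-1}IG\|_1=\int GU_b\le\|(1+H)^p-1\|_1\le C\theta$. Since $\psi_b$ is orthogonal to $z_b$, we get $|\int\phi z_b\,d\pi_b|\le C\theta$.

Where $H\le\sqrt\ve$ we have $|\phi|\le C\sqrt\ve$ and $|N|\le C\sqrt\ve|\phi|$. Elsewhere $|\phi|\le CH$ and $|N|\le C(H+H^p)$. Thus $\|N\|_1\le C\sqrt\ve\|\phi\|_s+C\theta$, and absorbing the first term we find $\|\phi\|_s\le C\theta$.

Now let $M\ge1$. Where $H>M$ we have $|N-H^p|\le C(\sqrt\ve+M^{-1}+M^{1-p})H^p$. Where $H\le M$ we have $|N|+H^p\le C_M(|\phi|^s+H^s)$, since $s\le\min\{2,p\}$. So
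$$
\|N-H^p\|_1\le C(\sqrt\ve+M^{-1}+M^{1-p})\theta+C_M\ve^{s-1}\theta .
$$
Finally $\int fz_b\,d\pi_b=\sum_{b'\ne b}F_{bb'}$. The last estimate in \eqref{reduced} follows from \eqref{Hf} and \eqref{cb} if we choose first $M$ large and then $\ve$ small.
\end{proof}

We now describe the ansatz. Let $(a_i)$ be a bounded, finite or countable family of at least two distinct points. Let $r_i>0$ satisfy $\sum r_i^m<\infty$. Let $R\ge\max\{4,2^{1/m}\}$ and $\la_i=r_i/R$. Given \emph{parameters}
$$
t_{ij}\in(0,R^{-m}],\qquad \xi_{ij}\in B_{1/2}(0)\qquad(j=0,1,2,\dots),
$$
the \emph{chain} at $a_i$ consists of the bubbles $U_{ij}$ with scales and centers
$$
\la_{i0}=\la_i,\qquad\la_{i,j+1}^m=t_{ij}\la_{ij}^m,\qquad x_{ij}=a_i-\la_{ij}\xi_{ij}.
$$
Put $V_i=\sum_jU_{ij}$ and $V=\sum_iV_i$. Uniformly in the parameters,
\begin{equation}\label{size}
U_{ij}(x)\approx\frac{\la_{ij}^m}{(\la_{ij}+|x-a_i|)^{2m}},\qquad
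\sum_j\la_{ij}^m\le2\la_i^m,\qquad V_i(x)\le C|x-a_i|^{-m}.
\end{equation}
We make three assumptions, involving a number $\ve>0$.
\begin{itemize}
\item[(H1)] Inequality \eqref{sparse} holds for every choice of the parameters.
\item[(H2)] For every $i$, $\displaystyle\ \la_i^m\sum_{l\ne i}\frac{\la_l^m}{|a_l-a_i|^{2m}}\le\ve R^{-m}$.
\item[(H3)] For every $i$, $\displaystyle\sum_{0<|a_l-a_i|\le r_i}\frac{\la_l^m}{|a_l-a_i|^{2m}}\le\ve\kappa_i$, where $\displaystyle\kappa_i=\sum_{|a_l-a_i|>r_i}\frac{\la_l^m}{(\la_l+|a_l-a_i|)^{2m}}$.
\end{itemize}
Since there are at least two points, (H3) forces $\kappa_i>0$.

\begin{proposition}\label{glue}
There are $\ve_0\in(0,1)$ and $R_0$, depending only on $n$ and $\sg$, such that the following holds. If (H1)--(H3) hold with $\ve\le\ve_0$ and $R\ge R_0$, then for some choice of the parameters there is a solution of $u=I(u^p)$ with $V/2\le u\le2V$.
\end{proposition}

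We first compute the multipliers. Below, $o(1)$ denotes a quantity that tends to zero as $\ve\to0$ and $R\to\infty$, uniformly in everything else.

For $b=(i,j)$, let $\theta_b^\downarrow$ be the sum of $\theta_{bb'}$ over $b'=(i,j')$ with $j'>j$. If $j\ge1$, let $\theta_b^\uparrow$ be the same sum over $j'<j$. If $j=0$, let $\theta_b^\uparrow$ be the sum over all bubbles of the chains with $|a_l-a_i|>r_i$. By \eqref{theta} and (H2),
\begin{equation}\label{updown}
\theta_{ij}^\downarrow\approx t_{ij},\qquad
\theta_{ij}^\uparrow\approx t_{i,j-1}\ \ (j\ge1),\qquad
c\la_i^m\kappa_i\le\theta_{i0}^\uparrow\le C\ve R^{-m}.
\end{equation}
All chains other than the $i$-th contribute at most $C\ve R^{-m}(\la_{ij}/\la_i)^m$ to $\theta_{ij}$. For $j\ge1$ this is at most $C\ve\theta_{ij}^\uparrow$. Summing over $j$, we also get
\begin{equation}\label{Theta}
\Theta_i:=\sum_j\int U_{ij}^p(V-V_i)\le C\ve R^{-m}.
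\end{equation}
By (H3), the chains with $0<|a_l-a_i|\le r_i$ contribute at most $C\ve\theta_{i0}^\uparrow$ to $\theta_{i0}$. In particular $\theta_b\le CR^{-m}$ for all $b$, and Proposition \ref{red} applies with $\eta=o(1)$.

In the notation of Lemma \ref{inter}, the bubbles counted in $\theta_b^\uparrow$ have $\ell+|y'|\ge R/2$. Those counted in $\theta_b^\downarrow$ have $\ell\le1/R$ and $|y'-\xi_b|\le1/R$. Hence, for $\ve$ small and $R$ large,
\begin{equation}\label{force}
\big|c_b-\theta_b^\downarrow z(\xi_b)+\theta_b^\uparrow e_0\big|\le\tfrac1{10}\big(\theta_b^\downarrow+\theta_b^\uparrow\big).
\end{equation}
So $c_{ij}=0$ forces $t_{ij}\approx t_{i,j-1}$. This alone would allow $t_{ij}$ to grow exponentially in $j$. The next lemma rules that out.

\begin{lemma}\label{drift}
Let $\ve$ be small and $R$ large. If $j\ge1$ and $c_{i0}=\dots=c_{i,j-1}=0$, then $t_{i,j-1}\le C\Theta_i$, with $C$ independent of $i$ and $j$.
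\end{lemma}

\begin{proof}
Assume $a_i=0$. Other singular points may accumulate at $0$, so we first replace $u$ by an approximate solution that is regular in $\R^n\setminus\{0\}$. Let $q=\sum_{j'\ge j}U_{ij'}^p\,c_{ij'}\cdot\zeta_{ij'}$. This function is supported in $B_{2\la_{ij}}(0)$, and $|q|+|x||\nabla q|\le o(1)V_i^p$. Fix an integer $N>1/\sg$ and define
$$
v_0=(1+h)V_i,\qquad v_{k+1}=I(v_k^p-q)\quad(0\le k\le N).
$$
Since $V_i\le I(V_i^p)\le(1+\ve)V_i$, induction gives $v_k=(1+o(1))V_i$.

We claim that $v_N$ and $v_{N+1}$ are $C^1$ away from $0$, with
\begin{equation}\label{grad}
|x|\,(|\nabla v_N|+|\nabla v_{N+1}|)\le CV_i .
\end{equation}
Indeed, fix $x_0\ne0$ and put $\tilde v_k(y)=v_k(x_0+|x_0|y)/V_i(x_0)$. By \eqref{size}, $\tilde v_k\approx1$ on $B_{1/2}(0)$, and $\tilde v_{k+1}=I(a\tilde v_k^p-\tilde q)$ with $a=|x_0|^{2\sg}V_i(x_0)^{p-1}\le C$ and $\|\tilde q\|_{C^1(B_{1/2})}\le C$. The source is positive and $\tilde v_{k+1}(0)\le C$, so the part of the source outside a ball about $0$ has a potential with bounded derivatives on smaller balls. By the interior H\"older estimates for Riesz potentials, each step therefore gains at least $\sg$ derivatives, on a slightly smaller ball, until $C^1$ is reached. This proves \eqref{grad}.

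Next let $V^*=V-V_i$. By \eqref{reduced}, $|u-v_1|\le CI(V^p-V_i^p)$, while $|u-v_0|\le2V^*$. Using the symmetry of $I$ and \eqref{sparse} for $V_i$ and $V^*$, we obtain
$$
\int V_i^p|v_1-v_0|\le C\int\big(V_i^pV^*+V_i(V^p-V_i^p)\big)\le C\int\big(V_i^pV^*+V_i(V^*)^p\big)\le C\Theta_i .
$$
Also $\int V_i^p|v_{k+1}-v_k|\le\int I(V_i^p)|v_k^p-v_{k-1}^p|\le C\int V_i^p|v_k-v_{k-1}|$. Hence
\begin{equation}\label{L1}
\int V_i^p|v_{N+1}-v_N|\le C\Theta_i .
\end{equation}

Put $g=v_N^p-q\approx V_i^p$, $v=v_{N+1}=Ig$ and $Lv=x\cdot\nabla v+mv$. Let $t=t_{i,j-1}$ and $\rho=(\la_{i,j-1}\la_{ij})^{1/2}$. Choose a smooth, radially nondecreasing $\chi$ with $\chi=0$ for $|x|\le\rho$, $\chi=1$ for $|x|\ge2\rho$, and $|\nabla\chi|\le C/\rho$. Then
\begin{equation}\label{poho}
-\int\chi g\,Lv=\frac{m\gamma}2\iint\big(\chi(x)-\chi(y)\big)\frac{|x|^2-|y|^2}{|x-y|^{2m+2}}\,g(x)g(y)\,dx\,dy .
\end{equation}
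To see this, replace $|x-y|^2$ in the kernel of $I$ by $Q=|x-y|^2+\delta(|x|^2+|y|^2)$. One computes $L_xQ^{-m}=-m(1+\delta)(|x|^2-|y|^2)Q^{-m-1}$, and symmetrization gives the regularized identity. Now let $\delta\to0$. On the left we integrate by parts and use \eqref{grad}. On the right the integrand is nonnegative, and we use monotone convergence.

In \eqref{poho} we may thus discard all but the region $\la_{i,j-1}\le|x|\le2\la_{i,j-1}$, $|y|\le\la_{ij}$. This shows that the right-hand side is at least $ct$. On the other hand, $\chi q=0$ and $(p+1)v^pLv=\operatorname{div}(xv^{p+1})$. Moreover $V_i\le C\la_{i,j-1}^{-m}$ for $|x|\ge\rho$, and $v=O(|x|^{-2m})$ at infinity. So \eqref{grad} and \eqref{L1} give
$$
ct\le\frac1{p+1}\int(x\cdot\nabla\chi)\,v^{p+1}+\int\chi|v_N^p-v_{N+1}^p||Lv|
\le Ct^{n/2m}+C\Theta_i .
$$
Since $t^{n/2m}\le R^{-\sg}t$, the lemma follows for large $R$.
\end{proof}

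\begin{proof}[Proof of Proposition \ref{glue}]
Write $c_b=(c_b^0,c_b')\in\R\times\R^n$. We have $\frac35\le z^0(\xi)\le1$ for $|\xi|\le\frac12$, and $z'(\xi)=\frac85\xi$ for $|\xi|=\frac12$. So \eqref{force} implies:
\begin{itemize}
\item[(a)] if $\theta_b^\downarrow\le\frac12\theta_b^\uparrow$, then $c_b^0<0$;
\item[(b)] if $\theta_b^\downarrow\ge3\theta_b^\uparrow$, then $c_b^0>0$;
\item[(c)] if $\theta_b^\downarrow\ge\frac12\theta_b^\uparrow$ and $|\xi_b|=\frac12$, then $c_b'\cdot\xi_b>0$.
\end{itemize}
Let $\tau_{ij}=\tau^{j+1}\la_i^m\kappa_i$ with $\tau\in(0,1)$. By (H2), $0<\tau_{ij}<R^{-m}$. We restrict the parameters to the convex set
$$
\mathcal X=\prod_b\Big([\tau_b,R^{-m}]\times B_{1/2}(0)\Big),
$$
which is compact and metrizable in the product topology. By \eqref{updown} we can fix $\tau=\tau(n,\sg)$ so that, on $\mathcal X$, the equality $t_b=\tau_b$ implies $\theta_b^\downarrow\le\frac12\theta_b^\uparrow$.

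Each $c_b$ is continuous on $\mathcal X$. Indeed, multiplying \eqref{sparse} by $|x|^{2m}$ and letting $|x|\to\infty$ gives $\int w^p\le C\sum\la_b^m$, the sum being over the subfamily. So the tails of $\sum_bU_b$ are uniformly small in $L^p$. Along a convergent sequence of parameters, $V$ therefore converges in $L^p$ and $G$ converges in $L^1$. Since $I:L^1\to L^1_{loc}$ is continuous, induction shows that every component of every Picard iterate of \eqref{system}, started at $0$, converges locally in measure. The iterates approach the solution in norm, uniformly in the parameters. Hence the bounded functions $h$ and $\psi_b$ converge locally in measure, and $c_b$ converges.

Let $\Pi_b$ be the nearest point projection onto the $b$-th factor of $\mathcal X$. By the Schauder--Tychonoff theorem, the map with components $\Pi_b\big((t_b,\xi_b)-c_b\big)$ has a fixed point in $\mathcal X$. At this point we fix $i$ and prove $c_{ij}=0$ by induction on $j$.

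Let $b=(i,j)$ and suppose $c_{ij'}=0$ for all $j'<j$. By \eqref{updown}, \eqref{Theta} and Lemma \ref{drift}, $\theta_b^\uparrow\le C\ve R^{-m}$. If $c_b^0>0$, the fixed point property gives $t_b=\tau_b$, which contradicts (a). If $c_b^0<0$, it gives $t_b=R^{-m}$. Then $\theta_b^\downarrow\ge cR^{-m}\ge3\theta_b^\uparrow$ for small $\ve$, which contradicts (b). So $c_b^0=0$, and $\theta_b^\downarrow>\frac12\theta_b^\uparrow$ by (a). If $c_b'\ne0$, then $|\xi_b|=\frac12$ and $c_b'$ is a negative multiple of $\xi_b$, which contradicts (c). Hence all $c_b$ vanish, and \eqref{reduced} completes the proof.
\end{proof}

\section{Classification of Singular Sets}

In this section $K\subset\R^n$ is compact. Lengths are measured with $u^{1/m}|dx|$, and completeness along $K$ means that every curve in $\R^n\setminus K$ that accumulates at $K$ has infinite length. We first express this in terms of $\W$; compare \cite{Ka}.

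\begin{proposition}\label{length}
Let $u$ be positive and continuous on $\R^n\setminus K$, and let $\mu$ be a measure with $\int U\,d\mu<\infty$. Consider the condition
\begin{equation}\label{div}
\int_0^1\mu(B_r(x))^{1/m}\frac{dr}{r^2}=\infty\qquad\text{for all }x\in K .
\end{equation}
If \eqref{div} holds and $u$ is bounded below by a positive multiple of $I\mu$, then $u$ is complete along $K$. Conversely, if $u=I\mu$ a.e. and $u$ is complete along $K$, then \eqref{div} holds.
\end{proposition}

\begin{proof}
If $|y-x|=r$, then $I\mu(y)\ge\gamma(2r)^{-2m}\mu(B_r(x))$. A curve that accumulates at $x$ crosses all small spheres about $x$. This gives the first assertion.

For the converse, suppose that the integral in \eqref{div} is finite at $0\in K$. Then the numbers $d_l=2^{lm}\mu(B_{2^{-l}}(0))$ satisfy $\sum_{l\ge0}d_l^{1/m}<\infty$. As $n\ge3$, the kernel $|x|^{-2m}$ is locally integrable to the power $\max\{1,1/m\}$. So for $r=2^{-k}$ the inequalities of H\"older and Minkowski give
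\begin{align*}
r^{1-n}\int_{B_r(0)}(I\mu)^{1/m}&\le C\Big(\int\frac{r^m\,d\mu(y)}{(r+|y|)^{2m}}\Big)^{1/m}
\le C\Big(C_\mu2^{-km}+\sum_{l=0}^k2^{-(k-l)m}d_l\Big)^{1/m}\\
&\le C_\mu2^{-k}+C\sum_{l=0}^k2^{-(k-l)/2}d_l^{1/m}.
\end{align*}
This is summable in $k$, so $|x|^{1-n}(I\mu)^{1/m}\in L^1_{loc}(\R^n)$. Hence bounded segments of almost every ray from $0$ have finite length. Following such a ray inwards from far away until it first meets $K$, we contradict completeness.
\end{proof}

We now choose the ends. Given finitely many disjoint balls $B^i=B_{r_i}(a_i)$, let $\omega_i$ be the uniform measure of mass $r_i^m$ on $B^i$. Put $\omega=\sum_i\omega_i$ and $\omega_J=\sum_{i\in J}\omega_i$. Note that $I\omega_i\approx U_{a_i,r_i}$. We call the balls a \emph{$\Lambda$-block} if
\begin{equation}\label{block}
\omega(B_r(x))\le\Lambda r^m\quad\text{for all }x,r,\qquad
\int(I\omega_J)^p\le\Lambda|\omega_J|\quad\text{for all }J .
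\end{equation}
A ball $B^i$ that meets $B_r(x)$ will be called \emph{small for $(x,r)$} if $r_i\le r$, and \emph{large for $(x,r)$} otherwise. The small balls lie in $B_{3r}(x)$. By disjointness there are at most $3^n$ large ones.

\begin{lemma}\label{blocks}
Let $K$ be $\sg$-null. Then $K$ has Lebesgue measure zero, and there is $\Lambda$ with the following property. For every nonempty compact $K'\subset K$ and every $\delta>0$, there is a $\Lambda$-block with centers in $K'$ such that $|\omega|\le\delta$ and $\W\omega\ge\frac1{60}$ on $K'$.
\end{lemma}

\begin{proof}
Let $\nu$ be $\Lambda_0$-admissible with $|\nu|\le\delta$ and $\W\nu\ge1$ on $K$, where $\Lambda_0$ does not depend on $\delta$. We have $\W\nu\le C(\mathcal M\nu)^{1/m}+|\nu|^{1/m}$, where $\mathcal M$ is the Hardy--Littlewood maximal function. The weak type inequality and $\delta\to0$ show that $K$ has measure zero.

We first move $\nu$ to a finite subset of $K'$. By compactness there is $\rho=2^{-k_0}$ with $\W_\rho\nu>\frac12$ on $K'$. For integers $k\le k_0$, choose sets $N_k\subset K'$, increasing in $k$, such that $N_k$ is maximal among the subsets of $K'$ with mutual distances greater than $2^{-k}$. For $y\in\R^n$, let $k(y)$ be the largest $k\le k_0$ with $\dist(y,K')\le2^{-k}$. Let $T(y)$ be a nearest point of $N_{k(y)}$, with ties broken by a fixed order. Then $|T(y)-y|\le2^{1-k(y)}$. Let $\nu'$ be the image of $\nu$ under $T$. For $x\in K'$ and $r\ge\rho$ we have $T(B_r(x))\subset B_{5r}(x)$, so $\W\nu'\ge\frac1{10}$ on $K'$.

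Next we select balls as in Cartan's lemma. For each atom $a$ of $\nu'$, let $r(a)>0$ be the largest $r$ with $\nu'(B_r(a))\ge r^m$. Going through the balls $B_{r(a)}(a)$ in order of decreasing radius, we pick disjoint ones $B^i=B_{r_i}(a_i)$ such that the balls $B_{2r_i}(a_i)$ cover all atoms. Then
\begin{equation}\label{cartan}
\nu'(B^i)=r_i^m,\qquad\nu'(B_r(a_i))\le r^m\quad\text{for }r\ge r_i .
\end{equation}
In particular $|\omega|\le\delta$. If some $B^i$ is small for $(x,r)$, the small balls have total mass at most $\nu'(B_{5r}(a_i))\le(5r)^m$. Each large ball has $\omega_i(B_r(x))\le r^m$. This proves the first half of \eqref{block}.

For the second half let $E=T^{-1}(\bigcup_{i\in J}B^i)$, so that $\nu(E)=|\omega_J|$. Fix $(x,r)$. The total mass of the small balls with $i\in J$ is the $\nu$-measure of the set of $y$ that $T$ maps into them. Such points $y$ with $2^{-k(y)}<6r$ lie in $E\cap B_{15r}(x)$. Those with $2^{-k(y)}\ge6r$ all have the same image, because the nets are nested and $B_{3r}(x)$ has diameter $6r$. So their mass is at most that of a single small ball. Consequently
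$$
\omega_J(B_r(x))^p\le C\nu_E(B_{15r}(x))^p+C\sum_{i\in J}\omega_i(B_{3r}(x))^p .
$$
By \eqref{wolff}, $\int(I\omega_J)^p\le C\int(I\nu_E)^p+C\sum_{i\in J}\int(I\omega_i)^p\le C(\Lambda_0+1)|\omega_J|$.

Finally let $x\in K'$. If $|x-a_i|\le4r_i$ for some $i$, then $\W\omega(x)\ge\frac15$. Otherwise $B^i\subset B_{3r}(x)$ whenever $B_{2r_i}(a_i)$ meets $B_r(x)$. Then \eqref{cartan} gives $\nu'(B_r(x))\le2^m\omega(B_{3r}(x))$ for all $r$, and $\W\omega(x)\ge\frac16\W\nu'(x)\ge\frac1{60}$.
\end{proof}

The next estimate does not depend on the number of balls in the block. Its first step adapts an argument from \cite{MV,KV}.

\begin{lemma}\label{oneblock}
Given $\Lambda$ and $\ve\in(0,1)$, the following holds for all sufficiently large $R$. The chains attached to any $\Lambda$-block, with $\la_i=r_i/R$, satisfy (H1) and (H2).
\end{lemma}

\begin{proof}
Here constants may depend on $\Lambda$. For $y\in B^l$ with $l\ne i$ we have $r_i<|y-a_i|\le2|a_l-a_i|$. By \eqref{block},
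$$
\sum_{l\ne i}\frac{r_l^m}{|a_l-a_i|^{2m}}\le C\int_{|y-a_i|>r_i}\frac{d\omega(y)}{|y-a_i|^{2m}}\le Cr_i^{-m}.
$$
So the left-hand side of (H2) is at most $CR^{-2m}$. It remains to prove (H1).

\emph{Step 1.} We show that
\begin{equation}\label{KV}
I(f^p)\le Cf\qquad\text{if }f=\sum_i\beta_iI\omega_i,\quad0\le\beta_i\le2 .
\end{equation}
Since $f/2$ is a convex combination of the functions $I\omega_J$, it is enough to take $f=I\omega_J$. Fix $x$ and put $\Phi(r)=\int_r^\infty\omega_J(B_\varrho(x))\varrho^{-2m-1}d\varrho$. Then $\Phi(r)\le C\min\{f(x),r^{-m}\}$. We split the balls into those small for $(x,2r)$, those large for $(x,2r)$, and those disjoint from $B_{2r}(x)$. With \eqref{block} this gives
$$
\int_{B_r(x)}f^p\le C\omega_J(B_{6r}(x))+C\sum_{i\in J}\int_{B_r(x)}(I\omega_i)^p+Cr^n\Phi(r)^p .
$$
Multiply by $r^{-2m-1}$ and integrate over $r>0$. The left-hand side becomes a multiple of $I(f^p)(x)$. Each of the three terms on the right gives at most $Cf(x)$. For the second we use $I((I\omega_i)^p)\le CI\omega_i$, and for the third we use $\int_0^\infty r^{2\sg-1}\min\{a,r^{-m}\}^pdr=Ca$.

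\emph{Step 2.} Let $w_i$ be the sum of a subfamily of the $i$-th chain. At a given point, let $U_{ij}$ be its largest term. By \eqref{size} and the geometric decay of the scales, $w_i\le CU_{ij}$ there. Hence $w_i^p\le U_{ij}^p+CU_{ij}^p(1-U_{ij}/w_i)$. The interactions of a bubble within its own chain sum to at most $CR^{-m}$. So Proposition \ref{lin} and \eqref{frac}, applied to this subfamily, give
$$
I(w_i^p)\le w_i+C\sum_jU_{ij}\,A_{ij}\Big(1-\frac{U_{ij}}{w_i}\Big)\le(1+CR^{-m/s'})w_i .
$$

\emph{Step 3.} Let $w=\sum_iw_i$ be the sum of an arbitrary subfamily. Let $\beta_i\la_i^m$ be the sum of $\la_{ij}^m$ over the terms of $w_i$, and let $f$ be as in \eqref{KV}. By \eqref{size}, $w_i\ge cR^{-m}\beta_iI\omega_i$ everywhere, and $w_i\le CR^{-m}\beta_iI\omega_i$ outside $B^i$. Since the balls are disjoint,
$$
w^p\le\Big(1+\frac\ve2\Big)\sum_iw_i^p+C_\ve R^{-mp}f^p .
$$
By Steps 1 and 2, $I(w^p)\le\big[(1+\frac\ve2)(1+CR^{-m/s'})+C_\ve R^{-2\sg}\big]w$. This proves (H1).
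\end{proof}

We can now prove existence, by superposing blocks whose masses decrease rapidly.

\begin{proposition}\label{exist}
If $K$ is $\sg$-null and has at least two points, then there is a complete solution on $\Sn\setminus K$.
\end{proposition}

\begin{proof}
Let $\ve=\ve_0$ be as in Proposition \ref{glue}. As the first block we take two disjoint balls centered in $K$. Let $\Lambda$ be as in Lemma \ref{blocks}, enlarged so that these two balls form a $\Lambda$-block. Fix $R\ge R_0$ so that Lemma \ref{oneblock} holds with $\ve/2$. Put $\ve_k=(1-2^{-k})\ve$.

\emph{Step 1: choice of the blocks.} Suppose that $k$ blocks have been chosen, and that their chains together satisfy (H1) with $\ve_k$. Call their indices \emph{old}. Let $Z_k$ be the set of their centers, and let $\rho_k$ be the minimum of $1/k$ and their radii. Put
$$
K_{k+1}=\{x\in K:\dist(x,Z_k)\ge\rho_k\}.
$$
If this set is empty, the next block is empty. Otherwise we take a \emph{new} block from Lemma \ref{blocks} with $K'=K_{k+1}$ and $\delta\le2^{-k}$ to be chosen.

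We require $\delta<\rho_k^m$, so that no ball contains another center from its own block or from an earlier one. Then every $\kappa_i$ contains a term $\kappa_i^0>0$ that comes from the first block and does not depend on later choices. Old and new centers are at least $\rho_k$ apart. So for small $\delta$,
\begin{align}
\sum_{l\text{ new}}\frac{\la_l^m}{|a_l-a_i|^{2m}}&\le2^{-k-2}\ve\min\{\kappa_i^0,(R\la_i)^{-m}\}&&\text{for all old }i,\label{s1}\\
\la_l^m\sum_{i\text{ old}}\frac{\la_i^m}{|a_l-a_i|^{2m}}&\le\tfrac14\ve R^{-m}&&\text{for all new }l.\label{s2}
\end{align}

We check that (H1) holds with $\ve_{k+1}$ if $\delta$ is small enough. Let $w_1$ and $w_2$ be sums of subfamilies of old and of new bubbles, and let $M_1$ and $M_2$ be the corresponding sums of $\la_b^m$. Let $O$ be an open set containing $K_{k+1}$ and contained in its $\rho_k/2$-neighborhood. We write $C_k$ for constants that depend on $K$ and the old blocks, and $C_O$ if they also depend on $O$. They do not depend on the subfamilies or on the parameters. We have $M_1\le C_k$ and $M_2\le\delta$, and \eqref{size} gives
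$$
M_1U\le C_kw_1,\qquad M_2U\le C_kw_2,\qquad w_1\le C_kM_1U\ \text{ in }O,\qquad w_2\le C_OM_2U\ \text{ outside }O .
$$
By Proposition \ref{lin}, $I(U^p1_O)\le C\pi(O)^{1/s'}U$. Hence
$$
I\big(\min\{w_1,w_2\}^p\big)\le C_k\pi(O)^{1/s'}w_1+C_O\delta^{p-1}w_2 .
$$
For $\eta>0$ we have $(w_1+w_2)^p\le(1+\eta)(w_1^p+w_2^p)+C_\eta\min\{w_1,w_2\}^p$. Therefore
$$
I((w_1+w_2)^p)\le\Big[(1+\eta)(1+\ve_k)+C_\eta C_k\pi(O)^{1/s'}+C_\eta C_O\delta^{p-1}\Big](w_1+w_2).
$$
Since $K$ has measure zero, we can choose $\eta$, then $O$, then $\delta$ so that the bracket is at most $1+\ve_{k+1}$.

\emph{Step 2: the solution.} The union of all blocks satisfies (H1) by monotone convergence. It satisfies (H2) by Lemma \ref{oneblock}, \eqref{s1} and \eqref{s2}. It satisfies (H3) by \eqref{s1}, because any other center in $B^i$ belongs to a later block. Proposition \ref{glue} gives $u=I(u^p)$ with $V/2\le u\le2V$.

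Outside any neighborhood of $K$, the function $V$ is continuous and $V/U$ lies between two positive constants. So $u/U$, viewed on $\Sn$, is locally bounded above and below on $\Sn\setminus K$, including at $-e_0$. Bootstrapping in the integral equation shows that it is smooth there.

\emph{Step 3: completeness.} Let $\mu=\sum_i\omega_i+\sum_{i,j}U_{ij}^p$. This is a finite measure, and $I\mu\le CR^mV\le CR^mu$. By Proposition \ref{length} it suffices to show that $\W\mu(x)=\infty$ for each $x\in K$. By dominated convergence, it is enough to find measures $\mu_k\le\mu$ with $|\mu_k|\to0$ and $\W\mu_k(x)\ge c$.

If $x=a_i$ for some $i$, take $\mu_k=U_{ik}^p$. If $x\in K_k$ for infinitely many $k$, take the measures $\omega$ of those blocks. In the remaining case, for every large $k$ there is $a_i\in Z_k$ with $0<|x-a_i|<\rho_k\le r_i$. Since $\rho_k\to0$, infinitely many different $i$ occur, and each of them has $\W\omega_i(x)\ge\frac12$.
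\end{proof}

It remains to compare $\sg$-null sets with capacity and with Hausdorff measure. Multiplying the measures by a constant, we may replace $\W\nu\ge1$ in the definition by $\W\nu\ge c$.

\begin{proposition}\label{null}
$K$ is $\sg$-null in each of the following cases:
\begin{itemize}
\item[(1)] $\sg\ge\frac12$ and $C_{\alpha,m+1}(K)=0$;
\item[(2)] the Hausdorff dimension of $K$ is less than $m$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) For $\rho>0$, let $\nu_\rho$ minimize the weakly continuous functional
$$
\int_\rho^\infty\!\!\int\nu(B_r(x))^{1+1/m}\,dx\,\frac{dr}{r^{n+2}}=\int\mathcal P_\nu\,d\nu,\qquad
\mathcal P_\nu(y)=\int_\rho^\infty\!\!\int_{B_r(y)}\nu(B_r(x))^{1/m}\,dx\,\frac{dr}{r^{n+2}},
$$
among probability measures on $K$, and let $e_\rho$ be the minimum. Note that $c\W_{\rho/2}\nu\le\mathcal P_\nu\le C\W_{2\rho}\nu$. We have $e_\rho\to\infty$ as $\rho\to0$. Otherwise a weak limit $\nu$ of the $\nu_\rho$ would have $\int\W\nu\,d\nu<\infty$, contrary to Proposition \ref{Wolff}.

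Varying $\nu_\rho$ towards a point mass shows that $\mathcal P_{\nu_\rho}\ge e_\rho$ on $K$. This function is continuous and has $\nu_\rho$-mean $e_\rho$, so equality holds on the support of $\nu_\rho$. Let $\nu$ be the convolution of $e_\rho^{-m}\nu_\rho$ with the uniform probability measure on $B_\rho(0)$. Then $|\nu|=e_\rho^{-m}\to0$, and $\W\nu\ge c$ on $K$. If $x\in\R^n$ and $y$ is a nearest point of the support of $\nu_\rho$, then
$$
\nu(B_r(x))\le e_\rho^{-m}\min\{1,(r/\rho)^n\}\,\nu_\rho(B_{2r+2\rho}(y)).
$$
Hence $\W\nu\le C$ everywhere, and in particular $\nu(B_r(x))\le Cr^m$. Since $p-1=2\sg/m\ge1/m$, it follows that
$$
\int_0^\infty\Big(\frac{\nu(B_r(x))}{r^m}\Big)^{p-1}\frac{dr}r\le C\W\nu(x)\le C .
$$
By \eqref{wolff}, $\nu$ is $C$-admissible.

(2) Choose $d\in(0,m)$ with $\mathcal H^d(K)=0$. Constants may now depend on $d$. Given $\delta\in(0,1)$, cover $K$ by finitely many balls $B_{\varrho_k}(y_k)$ with $\sum\varrho_k^d\le\delta$, and let $\mu$ have an atom of mass $\varrho_k^d$ at each $y_k$. For $a\in K$, let $r(a)\ge\min_k\varrho_k$ be the largest $r$ with $\mu(B_r(a))\ge r^d$. By Vitali's lemma there are finitely many disjoint balls $B^i=B_{r_i}(a_i)$, with $r_i=r(a_i)$, such that the balls $B_{5r_i}(a_i)$ cover $K$. Their measure $\omega$ has $|\omega|\le\sum r_i^d\le\delta$ and $\W\omega\ge\frac16$ on $K$.

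As in Lemma \ref{blocks}, the balls small for $(x,r)$ satisfy $\sum r_i^d\le(5r)^d$. For a Borel set $E$, H\"older's inequality and $\omega_i(E)\le r_i^m$ therefore give
$$
\omega_E(B_r(x))^p\le C\sum_{i\text{ small}}\big(r^dr_i^{m-d}\big)^{p-1}\omega_i(E)+C\sum_i\omega_i(E\cap B_r(x))^p .
$$
We insert this in the last integral of \eqref{wolff}. The first sum contributes at most
$$
C\sum_i\omega_i(E)\int_{r_i}^\infty\Big(\frac{r_i}r\Big)^{(m-d)(p-1)}\frac{dr}r\le C\omega(E).
$$
So does the second, because each $\omega_i$ is $C$-admissible by \eqref{wolff}. Thus $\omega$ is $C$-admissible.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Clearly (1) implies (2), and (3) implies (1) by Proposition \ref{exist}. Assume (2). In $\R^n$ we then have $u=I\mu$ with $\mu\ge u^p$. By Proposition \ref{MV}, $\mu$ is $\Lambda$-admissible for some $\Lambda$, and by Proposition \ref{length} it satisfies \eqref{div}. Both properties persist if we restrict $\mu$ to a large ball, so we may assume that $\mu$ is finite. The measures $\delta\mu$ with $\delta\to0$ show that $K$ is $\sg$-null. This proves the equivalence. The statement about dimension is Proposition \ref{null}(2).

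Now let $\sg<\frac12$, keep this $\mu$, and suppose that $\mathcal H^m(K)>0$. By Frostman's lemma there is a nonzero finite measure $\nu$ on $K$ with $\nu(Q)\le\ell_Q^m$ for every dyadic cube $Q$ of side $\ell_Q\le1$. We consider only such cubes with $\nu(Q)>0$, and let constants depend on $\mu$ and $\nu$. Put $d_Q=\mu(3Q)/\ell_Q^m$. By \eqref{wolff} and admissibility, for every Borel set $E$,
\begin{equation}\label{carl}
\sum_{3Q\subset E}\mu(3Q)\,d_Q^{p-1}\le C\mu(E).
\end{equation}
Taking $E=3Q$ gives $d_Q\le C$.

Let $\mathcal D_0$ consist of the cubes with $\mu(3Q)/\nu(Q)>\frac12$. For $k\ge1$, let $\mathcal D_k$ consist of those with $2^{-k-1}<\mu(3Q)/\nu(Q)\le2^{-k}$. The maximal cubes of $\mathcal D_k$ are disjoint, so $E_k=\bigcup_{Q\in\mathcal D_k}3Q$ has $\mu(E_k)\le C2^{-k}$. By \eqref{carl}, $\sum_{Q\in\mathcal D_k}\nu(Q)d_Q^{p-1}\le C$. Also $d_Q\le C2^{-k}$ on $\mathcal D_k$, and $\frac1m-(p-1)=\frac{1-2\sg}m>0$. Hence
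$$
\int\!\!\int_0^1\mu(B_r(x))^{1/m}\frac{dr}{r^2}\,d\nu(x)\le C\sum_Q\nu(Q)d_Q^{1/m}\le C\sum_{k\ge0}2^{-k(1-2\sg)/m}<\infty .
$$
This contradicts \eqref{div}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Clearly (1) implies (2), and (3) implies (1) by Propositions \ref{null} and \ref{exist}. Assume (2), so that $u=I\mu$ with $\mu$ satisfying \eqref{div}. If $C_{\alpha,m+1}(K)>0$, Proposition \ref{Wolff} gives a probability measure $\nu$ on $K$ with $\W\nu<\infty$ $\nu$-a.e. By the Besicovitch differentiation theorem, $\mu(B_r(x))/\nu(B_r(x))$ has a finite limit as $r\to0$ for $\nu$-a.e. $x$. At a point with both properties \eqref{div} fails. So (3) holds.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C1}]
Put $K=\Sn\setminus\Omega$. If $K$ is empty, take the round metric. If $K$ is a point, there is no such metric by \cite{CGS}. So let $K$ have at least two points. Since $P_1$ is the conformal Laplacian, Theorem \ref{T1} gives sufficiency.

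Conversely, let $g=u^{4/(n-2)}|dx|^2$ be complete with scalar curvature $R_g\ge0$, written by projection from a point of $\Omega$. It is known that $u(x)\to\infty$ as $x\to K$; see \cite{CHY}. We recall the reason. With $c_n=\frac{n-2}{4(n-1)}$, the function $1/u$ solves $(-\Delta_g+c_nR_g)(1/u)=0$, and the Euclidean Sobolev inequality holds for the quadratic form of this operator. For $x$ near $K$, Moser iteration bounds $u(x)^{-2n/(n-2)}$ by a constant times the Lebesgue measure of the unit $g$-ball about $x$. By completeness these balls leave every compact subset of $\Omega$ as $x\to K$, so their measure tends to zero.

Hence $u$, extended by $+\infty$ on $K$, is the increasing limit of the superharmonic functions $\min\{u,k\}$. So it is superharmonic in $\R^n$, and in particular locally integrable. This is condition (2) of Theorem \ref{T1}, and therefore $C_{1+2/n,\,n/2}(K)=0$.
\end{proof}

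\end{document}
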